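# The $E_8$ Masses of the Planar Ising Model in a Magnetic Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zamolodchikov's prediction for the low-lying spectrum of the scaling limit of the critical planar Ising model in a magnetic field. Below the two-particle threshold there are exactly three particles, with masses in the ratio $1:2\cos\frac\pi5:2\cos\frac\pi{30}$. We also prove that the ground state energy on a circle of any length is given exactly by the $E_8$ thermodynamic Bethe ansatz. The proof uses a family of bounded operators commuting with the Hamiltonian, reflection positivity, and the Lee–Yang theorem.

## 1. Introduction

The planar Ising model has two relevant parameters, the temperature and the magnetic field. At zero field its critical scaling limit is known explicitly: Chelkak, Hongler and Izyurov [CHI] computed the limits of all spin correlations and proved their conformal covariance. Building on this, Camia, Garban and Newman [CGN] constructed the scaling limit at the critical temperature in a small field.

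No solution of the lattice model is known when the field is nonzero. Nevertheless, A. Zamolodchikov [Z] predicted in 1989 that its scaling limit has eight particles, whose masses form the Perron–Frobenius vector of the $E_8$ Dynkin diagram. Three of them lie below the two-particle threshold, and the ratio of the two lightest masses is the golden ratio. The thermodynamic Bethe ansatz (TBA) then predicts the finite-volume ground state energy [AZ, KM, F]. The mass ratios have been confirmed numerically [YZ], and the golden ratio has been measured by neutron scattering [Co].

On the mathematical side, Camia, Jiang and Newman [CJN1] proved that there is a mass gap proportional to $h^{8/15}$. They pose the structure of the spectrum above the gap as an open problem [CJN2]. The $E_8$ structure has also been found in a different lattice model, the dilute $A_3$ model [WNS, BNW], which is believed to have the same scaling limit. There Suzuki [S] derived $E_8$ functional relations, and obtained the TBA from them under a conjecture on the location of zeros.

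In this paper we prove the TBA formula and the three mass ratios for the Ising model itself.

Our starting point is the continuum transfer operators of Bazhanov, Lukyanov and Zamolodchikov [BLZ], in the form of perturbed defect lines due to Runkel [R], Buecher–Runkel [BR] and Ambrosino–Runkel–Watts [ARW]. The defects, their products and their conservation law in Sections 2.2–2.3 come from these works, where the operators are formal power series. The functional relations are continuum versions of those in [ZPG, S]. Our contribution is the analysis. We show that the operators are bounded, find their exact growth, prove that the relevant eigenvalues have no zeros, and recover the Hamiltonian from their asymptotics.

### 1.1. Main results

Let $H_{\mathbf 1},H_\sigma,H_\chi$ be the irreducible Virasoro modules of central charge $\frac12$ and weights $0,\frac1{16},\frac12$. The state space of the critical model is $\mathcal H=\bigoplus_aH_a\otimes\overline H_a$, with vacuum $\Omega$. Let $\boldsymbol\sigma(x)$, $x\in\mathbb R/2\pi\mathbb Z$, be the spin field, with two-point function $|2\sin\frac{x-y}2|^{-1/4}$. Set
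$$\mathsf H(g)=L_0+\bar L_0-\tfrac1{24}-gW,\qquad W=\int_0^{2\pi}\boldsymbol\sigma(x)\,dx. \tag{1.1}$$
On a circle of length $R$ and in a field $h>0$, the Hamiltonian and momentum are
$$H_R=\tfrac{2\pi}R\,\mathsf H\big(h(\tfrac R{2\pi})^{15/8}\big),\qquad P=\tfrac{2\pi}R(L_0-\bar L_0).$$
Let $E(R)$ be the lowest eigenvalue of $H_R$. The other eigenvalues minus $E(R)$ are the *excitation energies*.

Label the $E_8$ diagram as the chain $1,3,5,7,8,6,2$, with the node $4$ attached to $8$. Let $\mathsf I$ be its incidence matrix and $\gamma=\pi/30$. Let $\nu$ be the positive vector with $\mathsf I\nu=2\cos\gamma\cdot\nu$ and $\nu_1=1$. Then $\nu_2=2\cos\frac\pi5$, $\nu_3=2\cos\frac\pi{30}$, and $\nu_a>2$ for $a\ge4$.

There is a constant $\kappa>0$ for which the following two theorems hold with $m_a=\kappa h^{8/15}\nu_a$.

**Theorem 1.1.** *Fix $h>0$. For large $R$ the ground state of $H_R$ is simple. Let $R\to\infty$ and let $p_R\in\frac{2\pi}R\mathbb Z$ tend to $p\in[-\infty,\infty]$. Then the counting measure of the excitation energies with momentum $p_R$ converges vaguely on $[0,2m_1)$ to the sum of the unit masses at*
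$$\sqrt{m_1^2+p^2},\qquad\sqrt{m_2^2+p^2},\qquad\sqrt{m_3^2+p^2}.$$

Let $\Phi$ be the matrix kernel with Fourier transform $\mathsf I\,(2\cosh\gamma p-\mathsf I)^{-1}$. The TBA equations are
$$\varepsilon_a(\theta)=m_aR\cosh\theta+\sum_b\Phi_{ab}*\log(1+e^{-\varepsilon_b})(\theta). \tag{1.2}$$
They have a unique solution with $\varepsilon_a-m_aR\cosh\theta$ bounded (Lemma 2.5).

**Theorem 1.2.** *For all $R,h>0$ one has $E(R)=\mathcal E(R)$, where*
$$\mathcal E(R)=-\frac{\tan\gamma}{120}\,R\sum_{a=1}^8m_a^2-\frac1{2\pi}\sum_{a=1}^8m_a\int_{\mathbb R}\cosh\theta\,\log(1+e^{-\varepsilon_a(\theta)})\,d\theta. \tag{1.3}$$

Now consider the lattice model with weights $\exp(\beta_c\sum_{x\sim y}\sigma_x\sigma_y+\mathcal C^{-1}h\delta^{15/8}\sum_x\sigma_x)$. The constant $\mathcal C$ is defined by $\mathbb E[\sigma_0\sigma_x]\sim\mathcal C^2|x|^{-1/4}$ on $\mathbb Z^2$ at zero field.

**Corollary 1.3.** *Let $\Lambda_0>\Lambda_1\ge\Lambda_2\ge\dots$ be the zero-momentum eigenvalues of the transfer matrix on a ring of $R/\delta$ sites. Then*
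$$\lim_{R\to\infty}\lim_{\delta\to0}\delta^{-1}\log(\Lambda_0/\Lambda_a)=m_a,\qquad a=1,2,3.$$
*In particular, the ratio of the first two gaps tends to $\frac{1+\sqrt5}2$.*

**Remark 1.4.** All eight masses enter (1.3). We do not prove that the five heavier ones, which lie inside the continuum, belong to stable particles. We do not construct the scattering matrix or evaluate $\kappa$. The results on the zero-field theory that we use are stated in Section 2.1.

### 1.2. Key steps in the proof

We use two couplings $\lambda=s^{15/16}$ and $\tilde\lambda=\tilde s^{15/16}$, where $s=re^\theta$ and $\tilde s=re^{-\theta}$. For a function of $\theta$ we write $F[j]=F(\theta+\frac{i\pi j}{15})$.

**Theorem 1.5.** *There are a constant $\varkappa>0$ and bounded operators $T(\lambda,\tilde\lambda)$ on $\mathcal H$, entire and even in $(\lambda,\tilde\lambda)$, with the following properties.*

1. *$\|T\|\le\exp C(1+|s|+|\tilde s|)$, and $T$ commutes with $\mathsf H(\varkappa\lambda\tilde\lambda)$.*
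2. *For real couplings $T$ is self-adjoint, and time reversal exchanges $T(\lambda,\tilde\lambda)$ and $T(\tilde\lambda,\lambda)$.*
3. *One has $T[16]=T$ and*
$$T[6]\,T\,T[-6]-T[6]\,T[5]-T[-5]\,T[-6]+1=T[3]\,T[-3]-T[8]. \tag{1.4}$$

*Proof.* See Section 2.3 and the Appendix. ∎

An eigenvalue $t(\theta)$ of $T$ gives eight functions $t_1=t,t_2,\dots,t_8$, polynomial in the shifts of $t$, which satisfy
$$t_a(\theta+i\gamma)\,t_a(\theta-i\gamma)=1+Y_a(\theta),\qquad Y_a=\prod_bt_b^{\mathsf I_{ab}}. \tag{1.5}$$
To pass from (1.5) to (1.2) one needs their growth and the absence of zeros. We first treat the zero-field operator $T^0(s)=T(s^{15/16},0)$ and its eigenvalue $t^0(s)$ on $\Omega$. Put $\kappa_0=2\gamma\sin(2\gamma)\,|\nu|^2$.

**Theorem 1.6.** *There is $A>0$ such that $\|T^0(s)\|\le Ce^{A(\operatorname{Re}s)_+}$ for $|\arg s|\le\frac{8\pi}{15}$. In closed subsectors of $|\arg s|<\frac{2\pi}5$,*
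$$\log t^0(s)=As+B_0/s+O(s^{-2}),\qquad\kappa_0AB_0=\pi^2/12.$$
*The functions $t_a^0$ have no zeros for $|\arg s|\le\gamma$.*

*Proof.* The growth comes from reflection positivity. Zeros would lower $\kappa_0AB_0$ by a multiple of $2\pi^2$, whereas reflection positivity gives $B_0\ge0$. See Sections 3.1–3.3. ∎

The next theorem says that for large $s$ the operator $T^0$ is, up to a scalar, an infinitesimal translation. It acts only on the factors $H_a$. Let $\phi_n\in H_\sigma$ be the component of energy $n+\frac1{16}$ of the chiral spin field applied to $\Omega$.

**Theorem 1.7.** *Let $K(s)=s(1-T^0(s)/t^0(s))$. There is a real $\beta\le48B_0$ such that, as $s\to+\infty$, $K(s)\to\beta L_0$ on the finite-energy vectors of $H_{\mathbf1}\oplus H_\sigma$. Moreover, $\|K(s)\phi_n\|\le C(1+n)^{6/5}$ uniformly in $s\ge1$.*

*Proof.* See Section 3.4. ∎

*Sketch of the proof of Theorem 1.2.* For small $g$, Theorem 1.6 shows that the ground state eigenvalue of $T$ solves the TBA equations. Theorem 1.7 identifies the coefficient of $1/s$ in its logarithm with the energy. The Lee–Yang theorem extends the identity to all $g$.

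*Sketch of the proof of Theorem 1.1.* The partition function of a torus can be computed by quantizing along either period. Comparing the two computations determines the excitation energies below $2m_1$ from the function $E(R)$.

### 1.3. Organization of the paper

Section 2 constructs the operators $T$ and derives the main results from Theorems 1.6 and 1.7. These two theorems are proved in Section 3, which uses only Sections 2.1–2.4. The Appendix contains the finite computations behind (1.4) and (1.5).

## 2. Transfer Operators and the Ground State Energy

### 2.1. Notation

#### 2.1.1. Diagrams

Put $\omega^t=e^{i\pi t/8}$, $q=\omega^3$ and $Q=q-q^{-1}$. The three modules are the simple objects $\mathbf1,\sigma,\chi$ of a unitary ribbon category, with $\sigma\sigma=\mathbf1\oplus\chi$ and $\sigma\chi=\sigma$. The duality maps $\cup:\mathbf1\to\sigma\sigma$ and $\cap=\cup^*$ satisfy $\cap\cup=\sqrt2$. In the braiding $c_{X,Y}$ the strand $X$ passes over $Y$, and
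$$c:=c_{\sigma,\sigma}=q+q^{-1}\cup\cap,\qquad\cap c=\omega^{-1}\cap.$$
We omit tensor signs and identity maps when no confusion can arise.

#### 2.1.2. Chiral fields

For an object $X$ let
$$\mathcal H(X)=\bigoplus_{a,b}H_a\otimes\overline H_b\otimes\operatorname{Hom}(ab,X),$$
so that $\mathcal H(\mathbf1)=\mathcal H$. The primary fields of weight $\frac1{16}$ give operator-valued distributions $\phi(x),\bar\phi(x):\mathcal H(X)\to\mathcal H(\sigma X)$, natural in $X$. The field $\phi$ acts on $H_a$ and splits a new $\sigma$-strand off $a$. The field $\bar\phi$ acts on $\overline H_b$, and its strand passes under $a$. We use the following standard properties; see [RS, H] for (F1)–(F3) and [GW] for the unitaries in (F4).

**(F1)** If $\Phi\in\{\phi,\bar\phi\}$ and $0<x-y<2\pi$, then
$$\Phi(x)\phi(y)=c\,\phi(y)\Phi(x),\qquad\Phi(x)\bar\phi(y)=c^{-1}\bar\phi(y)\Phi(x).$$
The relation $\bar\phi(x)\phi(y)=c\,\phi(y)\bar\phi(x)$ holds for all $x,y$.

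**(F2)** One has $\phi^*=\cap\phi$ and $\bar\phi^*=\cap\bar\phi$. For $x>y$ the *pair operator* $U(x,y)=\omega^{1/2}\cap\phi(x)\phi(y)$ is hermitian. Between finite-energy vectors, $(2\sin\frac t2)^{1/8}U(x+\frac t2,x-\frac t2)$ extends to an even analytic function of $t$ in $|\operatorname{Re}t|<2\pi$. It equals $1-\frac{t^2}4\sum_nL_ne^{-inx}+O(t^4)$. For some $N>0$, the spin field is $\boldsymbol\sigma=N\omega^{-1/2}\cap\phi\bar\phi$.

**(F3)** Carrying a strand $M$ under $a$ and over $b$ defines natural unitaries $\rho_M:\mathcal H(MX)\to\mathcal H(XM)$, with $\rho_{MM'}=\rho_{M'}\rho_M$. Put
$$\phi^o=c_{\sigma,M}\phi,\qquad\phi^u=c_{M,\sigma}^{-1}\phi,\qquad\bar\phi^u=c_{M,\sigma}^{-1}\bar\phi.$$
Then $\rho_M\phi^o=\phi\rho_M$ and $\rho_M\bar\phi^u=\bar\phi\rho_M$. Rotating the whole object gives $\Theta^{-1}$, where $\Theta=e^{2\pi i(L_0-\bar L_0)}$, and $\Phi(x+2\pi)=\Theta\Phi(x)\Theta^{-1}$.

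**(F4)** Diffeomorphisms of the circle act unitarily, and $\phi$ is covariant with weight $\frac1{16}$. The vacuum is Möbius invariant. Products of fields $\phi$ smeared in any fixed arc generate from $\Omega$ a dense subspace of each $H_a$. Time reversal is an antiunitary map exchanging $\phi$ with $\bar\phi$ and $c$ with $c^{-1}$.

**(F5)** $\|\phi(F)\|\le C\|F\|_{L^2}$. Wassermann [W] proves this for the spin-$\frac12$ primary fields of $SU(2)$ at level $2$. Those are products of $\phi$ with a free boson vertex operator, so it suffices to take matrix elements in the boson.

Rescaling arcs with (F4), we get from (F5)
$$\Big\|\int_x^y\phi\Big\|+\Big\|\int_x^y\bar\phi\Big\|\le C|y-x|^{15/16}. \tag{2.1}$$

**Lemma 2.1.** *The operator $W$ is bounded relative to $(1+L_0+\bar L_0)^{1/4}$.*

*Proof.* Split $W$ smoothly into pieces $W_j$ that raise the energy by an amount of order $2^j$, their adjoints, and a bounded part. Each $W_j$ is the spin field averaged over a time of order $2^{-j}$, with rapidly decaying tails. It is therefore a sum of $2^j$ terms, each of norm $O(2^{-7j/8})$ by (2.1), and distant terms commute. Hence $\|W_j\|\le C2^{j/8}$ and $\|[W_j^*,W_j]\|\le C2^{-3j/4}$. On vectors of energy much less than $2^j$ one has $W_j^*=0$, so $W_j$ has norm $O(2^{-3j/8})$ there. Summing over $j$ gives the claim. ∎

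Thus $\mathsf H(g)$ is a holomorphic family with compact resolvent and domain $D(L_0+\bar L_0)$. The finite-energy vectors form a core.

#### 2.1.3. Tori

The Taylor coefficients in $h$ of $Z_R(\tau,X)=\operatorname{Tr}e^{-\tau H_R+iXP}$ are the integrated spin correlations of the conformal theory on the torus with periods $(R,0)$ and $(X,\tau)$. These correlations are modular invariant [HK] and are given by the theta function formulae of [DSZ]. Bayraktaroglu and Izyurov [BI] proved that these formulae are the scaling limits of the lattice correlations. The Gaussian inequality [N] and the bound $\mathbb E[\sigma_x\sigma_y]\le C|x-y|^{-1/4}$ allow one to integrate and sum. We therefore have two facts.

**(T1)** $Z_R(\tau,X)$ depends only on $h$ and the isometry class of the torus.

**(T2)** The ratio of $Z_R(\tau,X)$ to its value at $h=0$ is the limit of the same ratio on the lattice, locally uniformly in $h\in\mathbb C$.

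### 2.2. Construction of the transfer operators

**Definition 2.2.** A *defect* is an object $M$ with maps $\mu:\sigma M\to M$ and $f:M\to M\sigma$ such that
$$(\mu\otimes1)(1\otimes f)-f\mu=c_{\sigma,M}-c_{M,\sigma}^{-1}. \tag{2.2}$$
We put $\bar\mu=(1\otimes\cap)(f\otimes1)c_{M,\sigma}^{-1}:\sigma M\to M$. A morphism of defects is a map commuting with $\mu$ and $\bar\mu$.

The product of two defects has
$$\mu_{MM'}=\mu_M+\mu_{M'}c_{\sigma,M},\qquad\bar\mu_{MM'}=\bar\mu_M+\bar\mu_{M'}c_{M,\sigma}^{-1}.$$
It satisfies (2.2): the two cross terms vanish by naturality, and the other two telescope.

The basic defect is $V(x)=\mathbf1\oplus\sigma$, for $x\ne0$. Its maps on the two summands are
$$\mu=(x,\ \cap),\qquad f=(Q\cup,\ Qx^{-1}),\qquad\bar\mu=(Q,\ \omega Qx^{-1}\cap).$$
Here (2.2) is the identity $c-c^{-1}=Q(1-\cup\cap)$.

On $\mathcal H(MX)$ put $\Psi=\mu\phi$ and $\bar\Psi=\bar\mu\bar\phi$. By (F1), $\phi^o(y)$ and $\bar\phi^u(y)$ commute with $\Psi(x)$ and $\bar\Psi(x)$ for $x>y$. Also $\phi^u(y)$ commutes with $\Psi(x)$ for $x<y$, and $\bar\phi^u$ always commutes with $\Psi$. Equation (2.2) says that
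$$[\Psi(y),f]=\phi^o(y)-\phi^u(y). \tag{2.3}$$
Consequently,
$$[\Psi(y),\bar\Psi(y)]=\cap(\phi^o-\phi^u)\bar\phi^u(y)=N^{-1}\omega^{1/2}\big(\boldsymbol\sigma^{\rm r}(y)-\boldsymbol\sigma^{\rm l}(y)\big), \tag{2.4}$$
where $\boldsymbol\sigma^{\rm r}$ and $\boldsymbol\sigma^{\rm l}$ are the spin fields on the two sides of $M$. The field $\boldsymbol\sigma^{\rm r}(y)$ commutes with $\Psi(x),\bar\Psi(x)$ for $x>y$, and $\boldsymbol\sigma^{\rm l}(y)$ does so for $x<y$.

Fix $g$ and put $\xi=-\frac i2N\omega^{-1/2}g$. Let $\mathcal L_M(y,x)$ be the ordered exponential of $\int_x^y(\Psi+\xi\bar\Psi)$, with larger arguments on the left. By (2.1) it exists as a Young integral in operator norm [L]. Its term of order $n$ has norm at most $(Cz)^n/(n!)^{15/16}$, where $z=(\|\mu\|+\|\xi\bar\mu\|)|y-x|^{15/16}$. We close the line by setting
$$T_M=\cap_M\,\rho_M\,\mathcal L_M(2\pi,0)\,\cup_M:\mathcal H\to\mathcal H, \tag{2.5}$$
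where $\cup_M:\mathbf1\to MM^*$ and $\cap_M:M^*M\to\mathbf1$ are the duality maps.

Finally let $T=T_{V(x)}$, with $x=\omega^{1/2}\lambda^2$, $g=\varkappa\lambda\tilde\lambda$ and $\varkappa^{-1}=N\sin\frac{3\pi}8$. After rescaling the summand $\sigma$,
$$\mu=\omega^{1/4}\lambda\,(1,\cap),\qquad\xi\bar\mu=\tilde\lambda\,(\omega^{-3/4},\omega^{1/4}\cap),\qquad\|f\|=O(|\lambda|^{-1}). \tag{2.6}$$
The shift $[1]$ multiplies $x$ by $\omega$ and preserves $g$.

### 2.3. Conservation law and functional relations

**Lemma 2.3.** *(i) $T_{MM'}=T_{M'}T_M$, and $T_M$ is additive in short exact sequences.*

*(ii) In (2.5), inserting a field at $y$ before all the others gives the same result as inserting it at $y+2\pi$ after all the others.*

*Proof.* (i) On $MM'$ the field is a sum $\Psi_1+\Psi_2$ of one term for each factor, and likewise for $\bar\Psi$. A field with index $1$ at $x$ commutes with a field with index $2$ at $y<x$. Hence $\mathcal L_{MM'}=\mathcal L_2\mathcal L_1$. By (F3), $\rho_M\mathcal L_2=\mathcal L_{M'}\rho_M$, and the product formula follows by naturality. In an exact sequence $\mathcal L_M$ is block triangular, and off-diagonal blocks do not contribute to (2.5).

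(ii) Give $M^*$ the transposed maps, for which $\cup_M$ and $\cap_M$ commute with $\mu$ and $\bar\mu$. Then $\Psi_1(y)\cup_M=-\Psi_2(y)\cup_M$. Move $\Psi_2(y)$ to the left past all other fields. The map $\rho_M$ turns it into $\Psi_1(y)$ on $M^*M$, and $-\cap_M\Psi_1=\cap_M\Psi_2$. By (F3),
$$\Psi_2(y)\rho_M=\rho_{M^*}^{-1}\Psi(y)\rho_{M^*}\rho_M=\rho_M\Theta\Psi(y)\Theta^{-1}=\rho_M\Psi(y+2\pi).$$
The same computation applies to $\bar\Psi$. ∎

*Proof of Theorem 1.5.* Analyticity, evenness, periodicity and the norm bound follow from (2.6).

Between finite-energy vectors, each Taylor coefficient of $T$ is an absolutely convergent integral of a conformal block. Conjugation by $e^{itL_0}$ shifts the fields $\phi$ by $t$ and fixes the fields $\bar\phi$. After a change of variables, the integrand changes only where a $\phi$ has crossed a $\bar\phi$. Crossing the base point has no effect, by Lemma 2.3(ii).

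The derivative at $t=0$ is therefore the insertion of $-\xi\int[\Psi(y),\bar\Psi(y)]\,dy$. Use (2.4), and move $\boldsymbol\sigma^{\rm r}$ to the far left and $\boldsymbol\sigma^{\rm l}$ to the far right. The same argument applies to $\bar L_0$, and we obtain
$$[L_0,T]=[\bar L_0,T]=\tfrac g2[W,T]. \tag{2.7}$$
Since the finite-energy vectors form a core, $T$ commutes with $\mathsf H(g)$.

Let the couplings be real. By (F2) and (2.6), minus the adjoint of $\Psi+\xi\bar\Psi$ is the field of a defect isomorphic to $V(\omega^{-1}x)$, with the same $g$. So $\mathcal L_{V(x)}^*$ is the inverse of the ordered exponential of that defect.

The Appendix gives a nondegenerate pairing $e:V(\omega^{-1}x)V(x)\to\mathbf1$ which is a morphism of defects. Thus $e\mathcal L_2\mathcal L_1=e$. Use $e$ to identify the dual object with $V(x)$, and write $\cup'$ for the inverse pairing. Then
$$T^*=e\mathcal L_1^{-1}\rho^{-1}\cup'=e\mathcal L_2\rho^{-1}\cup'=e\rho^{-1}\mathcal L_{V(x)}\cup'.$$
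By (F3), replacing $\rho^{-1}$ with $\rho$ costs a factor $\Theta$, which equals $1$ on $\mathcal H$. Hence $T^*=T$.

The statement about time reversal follows from (F4) and (2.6). Relation (1.4) is proved in Section A.2. ∎

For a scalar solution $t$ of (1.4) define
$$t_2=t[3]\,t[-3]-t[8],\qquad t_4=t_2[-\tfrac32]\,t[\tfrac52]-t[-\tfrac92],\qquad t_6=t_2[\tfrac12]\,t_2[-\tfrac12]-1.$$
Let $D^{(n)}$ be the tridiagonal determinant with diagonal $t[-\frac{n-1}2],\dots,t[\frac{n-1}2]$ and off-diagonal entries $1$. Put
$$(t_1,t_3,t_5,t_7,t_8)=(D^{(1)},D^{(2)},D^{(3)},D^{(4)},D^{(5)}).$$

**Proposition 2.4.** *Let $t$ be an entire solution of (1.4) with $t[16]=t$ and $t_2\not\equiv0$. Then (1.5) holds. If $t$ is real on the real axis, so are the $t_a$.*

*Proof.* See Section A.3. ∎

Suppose that $|t|\le Ce^{A(\operatorname{Re}s)_+}$ for $|\arg s|\le\frac{8\pi}{15}$, and that $t\sim e^{As}$ for $|\arg s|<\frac{2\pi}5$. Inspection of the definitions shows the following, on a strip slightly wider than $|\operatorname{Im}\theta|\le\gamma$. Each $t_a$ has one dominant monomial, a product of shifts $t[j]$ with $|j|\le\frac92$, and its other monomials are smaller by a factor $e^{-c|s|}$. By (1.5) the growth rates form an eigenvector of $\mathsf I$ with eigenvalue $2\cos\gamma$, so $t_a\sim e^{\nu_aAs}$. Likewise,
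$$\log t=As+B/s+O(s^{-2})\quad\Longrightarrow\quad\log t_a=\nu_a(As+B/s)+O(s^{-2}). \tag{2.8}$$

### 2.4. The integral equations

Let $\mathsf k(\theta)=15/(2\pi\cosh15\theta)$, whose Fourier transform is $1/(2\cosh\gamma p)$. For $u:\mathbb R\to\mathbb R^8$ put $\mathsf N[u]=\mathsf k*\log(1+e^{\mathsf Iu})$.

Suppose the $t_a$ are real on the real axis, solve (1.5), and are $O(\exp Ce^{|\operatorname{Re}\theta|})$. Then $|t_a(\theta\pm i\gamma)|^2=|1+Y_a(\theta)|$ for real $\theta$. The Poisson–Jensen formula in the strip $|\operatorname{Im}\theta|<\gamma$ gives $u\le\mathsf N[u]$ for $u=\log|t|$. Equality holds exactly when there are no zeros in the strip and the $Y_a$ are positive.

**Lemma 2.5.** *Let $w=A\nu(s+\tilde s)$, where either $\tilde s=re^{-\theta}$ or $\tilde s=0$. There is a unique solution of $u=\mathsf N[u]$ with $u-w$ bounded. It dominates every $u'\le\mathsf N[u']$ with $u'-w$ bounded above. As $\theta\to+\infty$, $u_1=As+B/s+o(1/s)$.*

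*If $\tilde s=0$, then $\kappa_0AB=\pi^2/12$. Otherwise $\varepsilon=\mathsf Iu$ solves (1.2) with $m_1R=4Ar\cos\gamma$, the coefficient $B$ is real-analytic in $r$, and*
$$\kappa_0AB=-\pi R\,\mathcal E(R). \tag{2.9}$$

*Proof.* The map $\mathsf N$ is monotone, and it is a contraction with constant $\cos\gamma$ for the norm $\max_a\|\cdot\|_\infty/\nu_a$. Also $\mathsf k*\mathsf Iw=w$. This gives existence, uniqueness and comparison, and shows $u\ge w$. Analyticity follows from the implicit function theorem.

With $\ell=\log(1+e^{-\mathsf Iu})$, the equation reads $u-w=(2\cosh\gamma p-\mathsf I)^{-1}\ell$ in Fourier space. Since $\mathsf I$ is invertible, this is equivalent to (1.2). The nearest pole is at $p=i$ and belongs to the eigenvector $\nu$. It gives
$$u_1-w_1\sim\frac{e^{-\theta}}{2\gamma\sin\gamma\,|\nu|^2}\int e^{\theta'}\nu\cdot\ell(\theta')\,d\theta'.$$
Adding the term $A\tilde s=Ar^2/s$ yields (2.9).

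For $\tilde s=0$ we get $\kappa_0AB=\int\mathsf Iw\cdot\ell$. The standard dilogarithm computation [AZ, KM] evaluates this integral as $\sum_a\mathcal R(1/(1+Y_a(-\infty)))$, where $\mathcal R$ is the Rogers dilogarithm and $Y(-\infty)$ comes from the positive constant solution of (1.5). The sum equals $\pi^2/12$ [Na]. ∎

Since $r^{15/8}=g/\varkappa$, the product $4Ar\cos\gamma$ is a constant multiple of $Rh^{8/15}$. This defines $\kappa$.

### 2.5. From the zero-field operator to Theorem 1.2

Let $\mathsf E(g)$ be the lowest eigenvalue of $\mathsf H(g)$. The next lemma follows the method of Penrose and Lebowitz [PL].

**Lemma 2.6.** *The function $\mathsf E$ is real-analytic on $(0,\infty)$. For $\tau,g\ge1$,*
$$\log\operatorname{Tr}e^{-\tau(\mathsf H(g)-\mathsf E(g))}\le C\tau g^2e^{-c\tau/g^2}. \tag{2.10}$$

*Proof.* Let $Z(g)=\operatorname{Tr}e^{-\tau\mathsf H(g)}$. For $|g|\le g_0$, perturbation theory gives $\log Z=-\tau\mathsf E(g)+O(e^{-c\tau})$. In particular $(\log Z)''(0)\le C\tau$.

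By the Lee–Yang theorem, the lattice ratios in (T2) have the form $\prod_j(1+g^2/y_j^2)$ with $y_j$ real. Hence $|\log(Z(g)/Z(0))|\le C\tau|g|^2$ for $\operatorname{Re}g^2\ge0$. By Vitali's theorem, $-\tau^{-1}\log Z$ converges in this sector to an analytic extension of $\mathsf E$.

The function $(\log Z+\tau\mathsf E)/(1+g^2)$ is $O(\tau)$ on the half-plane $\operatorname{Re}g^2\ge0$, and it is $O(e^{-c\tau})$ on a fixed boundary segment. That segment has harmonic measure at least $c/g^2$ seen from $g^2$. The two-constants theorem gives (2.10). ∎

*Proof of Theorem 1.2.* **Step 1: expansion in $\tilde\lambda$.** Write $T=T^0+\tilde\lambda T^1+\cdots$ and $\eta=|\tilde\lambda|(1+|s|)^{1/16}$. We claim that for $\eta\le\frac12$ and $|\arg s|\le\frac\pi2$,
$$\|T-T^0\|\le C\eta\,e^{A\operatorname{Re}s},\qquad\|T-T^0-\tilde\lambda T^1\|\le C\eta^2e^{A\operatorname{Re}s}. \tag{2.11}$$
By self-adjointness we may assume $\arg s\ge0$. Cut the circle into $n=\lceil1+|s|\rceil$ equal arcs. If $\eta\le1$, the term $\bar\Psi$ changes $\mathcal L$ on each arc by $O(1/n)$. Expand the product, and bound each run of unperturbed arcs by (3.2) below. This gives $\|T\|\le C(1+C/n)^ne^{A\operatorname{Re}s}$, and Cauchy's estimates in $\tilde\lambda$ give (2.11).

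For $r\le1$ and $\operatorname{Re}\theta\ge0$ one has $\eta\le2r^{15/16}e^{-7\operatorname{Re}\theta/8}$. By periodicity and the Phragmén–Lindelöf principle, also $\|T-T^0\|\le Cr^{15/16}$ for $\frac\pi2\le\operatorname{Im}\theta\le\frac{17\pi}{30}$.

**Step 2: the eigenvalue solves the TBA.** For small $g$ the ground state $\Omega_g$ is simple and $\langle\Omega,\Omega_g\rangle\ge\frac12$. So $\Omega_g$ is an eigenvector of $T$. Its eigenvalue $t(\theta)$ is even, real on the real axis, and satisfies
$$(t-t^0)\langle\Omega,\Omega_g\rangle=\langle\Omega,(T-T^0)\Omega_g\rangle. \tag{2.12}$$
By Step 1 and Theorem 1.6, $|t_a-t_a^0|\le Cr^{15/16}|t_a^0|$ for $\operatorname{Re}\theta\ge0$ and $|\operatorname{Im}\theta|\le\gamma$. For small $g$, therefore, the $t_a$ have no zeros in the strip and are positive on the real axis. So $u=\log t$ is the solution in Lemma 2.5 with $\tilde s=re^{-\theta}$. Denote its coefficient by $B(g)$.

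**Step 3: the coefficient is the energy.** The terms of first order in (2.7) give
$$\tilde\lambda T^1\Omega=\frac{g\,t^0}{2s}\,L_0^{-1}K(s)W\Omega.$$
The vector $W\Omega$ is a multiple of $\sum_n\phi_n\otimes\bar\phi_n$. By Theorem 1.7, the $n$th term of $L_0^{-1}K(s)W\Omega$ has norm $O(n^{1/5})$, uniformly in $s$. Since $\Omega_g\in D(L_0)$, dominated convergence applies to the scalar product with $\Omega_g$. The remainder in (2.11) is $O(s^{-7/4}t^0)$. So (2.12) gives
$$(B(g)-B_0)\langle\Omega,\Omega_g\rangle=\tfrac\beta2\,g\langle W\Omega,\Omega_g\rangle=-\tfrac\beta2\big(\mathsf E(g)-\mathsf E(0)\big)\langle\Omega,\Omega_g\rangle.$$
By Lemmas 2.5 and 2.6, the identity $B(g)-B_0=-\frac\beta2(\mathsf E(g)-\mathsf E(0))$ extends to all $g>0$.

**Step 4: the constant.** By (2.9), $B(g)\to+\infty$ as $g\to\infty$. Since $\mathsf E(g)\le\mathsf E(0)$, this forces $\beta>0$. By Theorem 1.7, $b:=48B_0/\beta\ge1$. Using $\mathsf E(0)=-\frac1{24}$, $\kappa_0AB_0=\pi^2/12$ and (2.9), we obtain
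$$E(R)=b\,\mathcal E(R)+\frac{\pi(b-1)}{12R}.$$
By (T1), $e^{-RE(\tau)}\le Z_\tau(R,0)=Z_R(\tau,0)$. Letting $\tau\to\infty$ gives $E(R)\le R\lim_\tau E(\tau)/\tau$. But $\mathcal E(R)$ is linear in $R$ up to an exponentially small term. Hence $b\le1$, and so $b=1$. ∎

### 2.6. Tori and the proof of Theorem 1.1

Write $E(R)=e_\infty R-\varpi(R)$, where $e_\infty R$ is the first term of (1.3). From (1.2),
$$0<\varpi(R)=\sum_{a\le3}\frac{m_a}\pi K_1(m_aR)+O(e^{-2m_1R}),$$
where $K_1$ is the Bessel function. Put $\Xi_R(\tau,X)=e^{\tau E(R)}Z_R(\tau,X)$. Quantize the same torus along its other period, of length $R'=\sqrt{\tau^2+X^2}$, and set $\tau'=\tau R/R'$. Then (T1) gives, for some $X'$,
$$\Xi_R(\tau,X)=e^{\tau'\varpi(R')-\tau\varpi(R)}\,\Xi_{R'}(\tau',X'). \tag{2.13}$$

*Proof of Theorem 1.1.* **Step 1: an a priori gap.** In physical units, (2.10) gives $\log\Xi_R(R^6,0)=O(e^{-cR^{5/4}})$. By (2.13) with $X=0$, it follows that $\log\Xi_{R^6}(R,0)\le e^{-(m_1-o(1))R}$.

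So for large $R$ the ground state is simple, and it has zero momentum by time reversal. The excitation energies $\Delta_j$ satisfy
$$\sum_je^{-\tau\Delta_j}\le e^{-(m_1-o(1))\tau} \tag{2.14}$$
at $\tau=R^{1/6}$, and hence at all larger $\tau$.

**Step 2: each momentum separately.** Fix $M<2m_1$ and a small $\epsilon>0$. Let $R^{1/6}\le\tau\le\epsilon R$ and $|X|\le R/2$. Then $R'\ge\tau$ and $\tau'\ge(2-4\epsilon^2)\tau$. By (2.14) on the circle of length $R'$, the last factor in (2.13) is $1+O(e^{-M\tau})$. Therefore
$$\Xi_R(\tau,X)=1+R\sum_{a\le3}\frac{m_a\tau}{\pi R'}K_1(m_aR')+O(e^{-M\tau}).$$
Take Fourier coefficients in $X$, using
$$\int_{\mathbb R}e^{-ipX}\frac{m\tau}{\pi R'}K_1(mR')\,dX=e^{-\tau\sqrt{m^2+p^2}}.$$
The range $|X|>R/2$ contributes $O(e^{-M\tau})$. With $\omega_a=\sqrt{m_a^2+p_R^2}$ we obtain
$$\sum_{j:\,P_j=p_R}e^{-\tau\Delta_j}=\sum_{a\le3}e^{-\tau\omega_a}+O(e^{-M\tau}). \tag{2.15}$$

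**Step 3: extracting the levels.** Choose $M$ different from the limits of the $\omega_a$, and absorb the terms with $\omega_a>M$ into the error. If the term $\omega_1$ remains, put $y_j=e^{-\tau_1(\Delta_j-\omega_1)/2}$ with $\tau_1=\epsilon R$. By (2.15) at $\tau_1/2$ and $\tau_1$, both $\sum y_j$ and $\sum y_j^2$ equal $1+O(e^{-cR})$. So exactly one $y_j$ equals $1+O(e^{-cR})$, and the corresponding level is $\omega_1+O(e^{-cR})$.

Remove this level and the term $\omega_1$ from (2.15). The identity remains true for $\tau\le\epsilon'R$ if $\epsilon'$ is small enough. Repeat the argument for $\omega_2$ and $\omega_3$. What is left of the sum is $O(e^{-M\tau})$ at some $\tau$ of order $R$, so all other levels are at least $M-o(1)$. Since $M<2m_1$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 1.3.* At $h=0$ the lattice partition function, divided by its bulk factor, converges to $Z_R(\tau,X)$, by Kaufman's formula for the spectrum [K]. By (T2) the same holds for every $h$. Averaging over $X$ gives convergence of the Laplace transforms of the zero-momentum spectra, and hence of the eigenvalues. Now apply Theorem 1.1 with $p=0$. ∎

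## 3. Proofs of the main asymptotic Theorems 1.6 and 1.7

In this section $\tilde\lambda=0$. We also allow a position-dependent coupling $\lambda(x)=p(x)^{15/16}$, where $p$ is a smooth positive density, and we write $Z[p]$ for the vacuum expectation of $T$. By (F4) and Lemma 2.3(ii), diffeomorphisms act on these operators by transporting the measure $p\,dx$.

### 3.1. Reflection positivity and the growth of $T^0$

Let $M=V(x)^{\otimes k}$. By (2.6), its field is $\omega^{1/4}\lambda\Psi_0$ with $\Psi_0$ hermitian. Indeed, the term of each factor is conjugate, by a unitary braiding, to the term of the first factor. With $\Omega_M=\cup_M\Omega$ one has $\langle\Omega,T_M\Omega\rangle=\langle\Omega_M,\mathcal L_M(2\pi,0)\Omega_M\rangle$.

Map the circle to the line by $y=-\cot\frac x2$, and let $\mathsf P\ge0$ generate translations in $y$. The $n$-point function of $\Psi_0$ is homogeneous of degree $-n/16$. On ordered points, multiplying it by $\omega^{n/4}$ is thus the same as continuing it to the points $-iy_j$. Define
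$$v[p]=\sum_n\int_{0>y_1>\dots>y_n}\prod_j\lambda(y_j)\;e^{y_1\mathsf P}\Psi_0(0)e^{(y_2-y_1)\mathsf P}\cdots\Psi_0(0)\Omega_M\,dy.$$
This vector depends only on $p$ in the half-circle $(0,\pi)$. The series converges by the factorial bound of Section 2.2. If $p^{\rm r}(x)=p(-x)$, then
$$\langle\Omega,T_M\Omega\rangle=\langle v[p^{\rm r}],v[p]\rangle. \tag{3.1}$$
This is reflection positivity. The next lemma is a form of the $g$-theorem of Friedan and Konechny [FK].

**Lemma 3.1.** *For $s>0$, $t^0(s)$ is positive and $u=\log t^0$ is convex. The limit $A=\lim_{s\to\infty}u(s)/s$ lies in $(0,\infty)$.*

*Proof.* Consider a constant density $s$ with $t^0(s)>0$, and let $\mathsf h(x-y)$ be the Hessian of $\log Z[p]$ there. For $\eta$ supported in $(0,\pi)$, (3.1) gives $Z[s+\eta]^2\le Z[s+\eta+\eta^{\rm r}]\,Z[s]$. Letting $\eta$ concentrate at a point shows that $\mathsf h\ge0$ away from $0$.

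An insertion on an arc of length $\epsilon$ has norm $O(\epsilon^{15/16})$. So the only part of $\mathsf h$ concentrated at $0$ is a multiple of $\delta_0$, which comes from the change of variable from $\lambda$ to $p$. Therefore $\int(1-\cos x)\,\mathsf h(x)\,dx\ge0$.

By Möbius invariance, $Z$ is unchanged when $p$ is multiplied by a Poisson kernel $1+2\epsilon\cos x+\cdots$. Hence $\int\cos x\,\mathsf h(x)\,dx=0$. It follows that $u''=2\pi\int\mathsf h\ge0$.

Near $0$ one has $t^0=1+\sqrt2+Gs^{15/8}+\cdots$ with $G>0$. So $u$ is increasing and convex, and $t^0$ stays positive. The limit $A$ is finite by Theorem 1.5. ∎

**Proposition 3.2.** *The function $u(s)-As$ decreases to a finite limit. For $0\le\arg s\le\frac\pi2$,*
$$\|\mathcal L_V(y,x)\|\le C\exp\big(A\,\tfrac{y-x}{2\pi}\operatorname{Re}s\big). \tag{3.2}$$

*Proof.* Let $s>0$. By covariance, the supremum over $X$ of the norm of $\mathcal L_V(y,x)$ on $\mathcal H(VX)$ depends only on $z=s(y-x)/2\pi$. Call it $\mathsf n(z)$.

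Let $\mathsf a$ be the block of $\mathcal L_V(\pi,0)$ from the summand $\mathbf1$ to itself. It is a sum of integrals of products of commuting pair operators, so it is self-adjoint. Project $v[s]$ in (3.1) onto the vacuum of the summand $\mathbf1^{\otimes k}$. This gives
$$t^0(s)^k=\|v[s]\|^2\ge\langle\Omega,\mathsf a^k\Omega\rangle^2.$$
The operator $\mathsf a$ commutes with the bounded fields smeared in $(\pi,2\pi)$. By (F4), its norm on every $H_a$ is therefore at most $\lim_k\langle\Omega,\mathsf a^{2k}\Omega\rangle^{1/2k}$. We conclude that
$$\|\mathsf a\|^2\le t^0(s)=t^0(2z).$$

Next we bound the other blocks. Over a step of size $\epsilon$ in $z$, the diagonal blocks of $\mathcal L_V$ are $1+O(\epsilon^{15/8})$. So the norms $y_n$ of an off-diagonal block after $n$ steps satisfy $y_{n+1}\le(1+C\epsilon^{15/8})y_n+C\|\mathsf a_n\|$. The same recursion bounds the remaining diagonal block in terms of the off-diagonal ones. Fix $\epsilon$ with $C\epsilon^{7/8}<A/4$. It follows that if $\|\mathsf a\|\le C_1e^{A'z'}$ for all $z'\le z$, with $A/2\le A'\le A$, then $\mathsf n(z)\le C_2e^{A'z}$.

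For large $z$, convexity allows the choice $A'=(u(2z)-u(0))/2z$. Hence
$$\mathsf n(z)\le C\,t^0(2z)^{1/2}\le C'e^{Az}.$$
On the other hand $t^0(s)\le C_z\,\mathsf n(z)^{s/z}$, which gives $\mathsf n(z)\ge e^{Az}$. So $u(s)-As$ is bounded. Being convex, it decreases to a limit.

We have proved (3.2) for real $s$. For $\arg s=\frac\pi2$ the number $\omega^{1/4}\lambda$ is purely imaginary, so $\mathcal L_V$ is unitary. The Phragmén–Lindelöf principle gives (3.2) in the sector. ∎

The bound on $T^0$ in Theorem 1.6 follows for $|\arg s|\le\frac\pi2$ from (3.2) and self-adjointness. By periodicity, $T^0$ is bounded on both edges of the strip $\frac\pi2\le\operatorname{Im}\theta\le\frac{17\pi}{30}$, and hence inside it.

### 3.2. The expansion at infinity

Divide (1.4) by $e^{2As\cos(\pi/5)}$, and note that $1+2\cos\frac{2\pi}5=2\cos\frac\pi5$. For $\hat T=e^{-As}T^0$ and real $s$ we get
$$\hat T[6]\,\hat T\,\hat T[-6]=\hat T[3]\,\hat T[-3]+O(e^{-cs}) \tag{3.3}$$
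in operator norm. The linearization of this relation is $\mathsf DF=F[6]-F[3]+F-F[-3]+F[-6]$.

**Lemma 3.3.** *Let $F$ be a Banach-valued analytic function of norm at most $1$ on $\{\operatorname{Re}\theta\ge\theta_0,\ |\operatorname{Im}\theta|\le\frac{2\pi}5\}$. Suppose $\|\mathsf DF\|\le e^{-\varrho\theta}$ on the real axis, where $1<\varrho<3$. Then $F=F_1e^{-\theta}+O(e^{-\varrho\theta})$ in every narrower strip, with constants independent of $F$.*

*Proof.* The symbol of $\mathsf D$ is $\cosh\frac{\pi p}2/\cosh\frac{\pi p}{10}$. Its fundamental solution is
$$G(\theta)=\tfrac1{2\pi}\big(\operatorname{sech}(\theta+\tfrac{i\pi}{10})+\operatorname{sech}(\theta-\tfrac{i\pi}{10})\big),$$
which is analytic for $|\operatorname{Im}\theta|<\frac{2\pi}5$.

In $\int_{\theta_0}^\infty G(\theta-\theta')\,\mathsf DF(\theta')\,d\theta'$, move each of the five contours so that $F$ is evaluated on the real axis. For $\theta$ near the real axis, the result is $F(\theta)$ plus integrals over vertical segments at $\theta_0$. This identity continues analytically in $\theta$. It remains to use $G(\theta)=\mathrm{const}\cdot e^{\mp\theta}+O(e^{\mp3\theta})$ as $\operatorname{Re}\theta\to\pm\infty$. ∎

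The function $e^{-As}t^0$ is bounded in the right half-plane and has a positive limit along the real axis. It therefore has the same limit in every smaller sector, and by (3.3) the limit is $1$. Apply Lemma 3.3 to its logarithm, with $\varrho=2$. This gives the expansion in Theorem 1.6 for some $B_0$. Since $u(s)-As$ decreases to $0$,
$$B_0\ge0.$$

### 3.3. Absence of zeros

We write $t_a$ for $t_a^0$, with $s=e^\theta$. As $\operatorname{Re}\theta\to-\infty$, the functions $t_1,\dots,t_8$ tend to
$$1+\sqrt2,\ \ 2+\sqrt2,\ \ 2+2\sqrt2,\ \ 3+2\sqrt2,\ \ 5+3\sqrt2,\ \ 5+4\sqrt2,\ \ 9+6\sqrt2,\ \ 16+12\sqrt2.$$
By (2.8), they have finitely many zeros in the strip $|\operatorname{Im}\theta|\le\gamma$.

**Lemma 3.4.** $\kappa_0AB_0\equiv\pi^2/12\pmod{2\pi^2}$.

*Proof.* Integrate the form
$$\sum_{a,b}\mathsf I_{ab}\log t_a(\theta+i\gamma)\,d\log t_b(\theta)$$
around the half-strip $\{-\gamma\le\operatorname{Im}\theta\le0,\ \operatorname{Re}\theta\le X\}$, and take real parts. If zeros lie on the horizontal sides, indent both sides in the same way. Take the branches given by (2.8) near $X$, with disjoint cuts running from the zeros to $-\infty$.

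*The zeros.* If $t_b(\theta_0)=0$, then $Y_b(\theta_0+i\gamma)=-1$ by (1.5). So the residue contributes an integer multiple of $2\pi i\log(-1)$. If $t_a(\theta_0+i\gamma)=0$, then $Y_a(\theta_0)=-1$. So the cut contributes an integer multiple of $2\pi i(\log(-1)-\log Y_a(-\infty))$. Since $Y_a(-\infty)>0$, all these contributions have real part in $2\pi^2\mathbb Z$.

*The horizontal sides.* Integrate the lower side by parts and use (1.5). The upper side minus the lower side, both oriented to the right, equals
$$\sum_a\Big(\int_{-\infty}^X\log(1+Y_a)\,d\log Y_a-\big[\log Y_a(\theta)\log t_a(\theta-i\gamma)\big]_{-\infty}^X\Big).$$
The integral is an increment of a branch of $-\mathrm{Li}_2(-Y_a)$. At positive $Y_a$, a change of branch alters its real part by an element of $2\pi^2\mathbb Z$. The same is true of the product of logarithms at $-\infty$.

Now use $-\mathrm{Li}_2(-Y)=\frac12\log^2Y+\frac{\pi^2}6+o(1)$ as $Y\to+\infty$. Modulo $2\pi^2$, the real part tends to
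$$\sum_a\Big(\tfrac{\pi^2}6+\mathrm{Li}_2(-Y_a)+\tfrac12\log Y_a\log(1+Y_a)\Big)\Big|_{-\infty}=\sum_a\mathcal R\Big(\frac1{1+Y_a(-\infty)}\Big)=\frac{\pi^2}{12}.$$

*The right side.* Insert (2.8). The terms in $s^2$ and $s^{-2}$ are purely imaginary. The cross terms give $2\gamma\sin\gamma\,(\nu\cdot\mathsf I\nu)AB_0=\kappa_0AB_0$. Cauchy's theorem completes the proof. ∎

*End of the proof of Theorem 1.6.* Let $u^*$ be the solution in Lemma 2.5 with $\tilde s=0$, and let $B^*$ be its coefficient. By comparison, $d=u^*-\log|t|\ge0$. Moreover $d\ge\mathsf N[u^*]-\mathsf N[\log|t|]$.

Suppose that $d\not\equiv0$. Since $\mathsf k>0$ and the diagram is connected, every component of $d$ is then positive everywhere. For $\theta$ beyond some $\theta_0$,
$$\log(1+e^{\mathsf Iu^*})_a-\log(1+|Y_a|)\ge(1-e^{-3\theta})(\mathsf Id)_a.$$
The operator $\mathsf k*\mathsf I$ fixes $\nu e^{-\theta}$ and multiplies $\nu e^{-2\theta}$ by $\cos\gamma/\cos2\gamma>1$. So $w=\nu(e^{-\theta}+e^{-2\theta})1_{\theta\ge\theta_0}$ satisfies $w\le\mathsf k*\big((1-e^{-3\theta})\mathsf Iw\big)$ beyond some $\theta_1$.

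Choose $\epsilon>0$ with $d\ge\epsilon w$ on $[\theta_0,\theta_1]$. Then $y=(\epsilon w-d)_+$ is bounded and satisfies $y\le\mathsf k*\mathsf Iy$, so $y=0$. Hence $B^*-B_0=\lim e^\theta d_1>0$.

We now have $0\le\kappa_0AB_0<\kappa_0AB^*=\pi^2/12$, which contradicts Lemma 3.4. Thus $d\equiv0$ and $B_0=B^*$. Equality in the Poisson–Jensen formula excludes zeros in the open strip. On its boundary, $|t_a|^2=1+Y_a>1$. ∎

### 3.4. The transfer operator as an infinitesimal translation

Write $\boldsymbol\sigma=\sum_{a,a'}\hat\phi_{a'a}\otimes\bar\phi_{a'a}$. The blocks $\hat\phi_{a'a}:H_a\to H_{a'}$ are nonzero multiples of the chiral fields. Let $\hat\phi_l$ be the mode that lowers the energy by $l$. The modes are uniformly bounded by (F5).

**Lemma 3.5.** *(i) Between unit vectors of energy at most $E$, the analytic function in (F2) and each of its derivatives are bounded on $[-1,1]$ by a power of $2+E$.*

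*(ii) If $w$ is a unit vector of large energy $E$, then $\|\hat\phi_lw\|\ge c/E$ for some $l\ge1$.*

*Proof.* Call the function $\Pi(t)$. In the lower half-plane it is a series $\sum_l\Pi_le^{-ilt}$ with bounded coefficients and $l\ge-E-1$. Since it is even, $|\Pi(t)|\le Ce^{CE|\operatorname{Im}t|}/|\operatorname{Im}t|$ for $|\operatorname{Im}t|\le1$. Apply Cauchy's formula on circles of radius $1/(2+E)$, with a weight vanishing where they meet the real axis. This gives (i).

For (ii), take the expectation in $w$. The coefficients $\Pi_l$ with $l\le-2$ are then bounded by $C\epsilon^2$, where $\epsilon=\max_{l\ge1}\|\hat\phi_lw\|$. By (F2) and evenness, the integral of $\Pi(t)(1-t^2)t^{-3}$ over the lower unit semicircle has modulus at least $cE$.

The terms with $l>-2$ contribute $O(1)$. For the others, move the path to the real axis, with a detour of radius $1/E$ around $0$. They contribute $O(\epsilon^2E^3)$. Hence $\epsilon\ge c/E$. ∎

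*Proof of Theorem 1.7.* **Step 1: commutator bounds.** Write $T^1=\int J(y)\otimes\bar\phi(y)\,dy$, block by block. The chiral operator $J(y)$ is obtained by inserting a bounded morphism between $\mathcal L(2\pi,y)$ and $\mathcal L(y,0)$. So $\|J(y)\|\le Ce^{A\operatorname{Re}s}$ for $0\le\arg s\le\frac\pi2$, by (3.2). The proof of (2.7), with the point $y$ held fixed, gives
$$[L_0,J(y)]=\tfrac12\varkappa\lambda\,[\hat\phi(y),T^0]. \tag{3.4}$$
Extract a mode by averaging over rotations, and take adjoints for $\arg s<0$. For $|\arg s|\le\frac\pi2$ we get
$$\|[\hat\phi_l,T^0]\|\le C|l|\,|s|^{-15/16}e^{A\operatorname{Re}s}. \tag{3.5}$$

There is also a local version. By (2.3), for smooth $F$ supported in $(x,y)$,
$$\phi^o(F)\,\mathcal L(y,x)-\mathcal L(y,x)\,\phi^u(F)=\int F'(z)\,\mathcal L(y,z)\,f\,\mathcal L(z,x)\,dz,$$
and $\|f\|=O(s^{-15/16})$. Apply this twice and close the two strands with $\cap$. It follows that a smeared pair operator $U=\cap\phi(F_1)\phi(F_2)$, supported in $(0,y)$ or in $(y,2\pi)$, satisfies
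$$\|[U,J(y)]\|\le C_U\,s^{-15/16}e^{As},\qquad s\ge1. \tag{3.6}$$

**Step 2: the limit exists.** Let $\mathsf X=T^0/t^0-1$, for large $|s|$ with $|\arg s|\le\frac{2\pi}5$. Its hermitian and antihermitian parts commute with $L_0$, annihilate $\Omega$, and satisfy the commutator bound $C|l||s|^{-15/16}$.

Let $w$ be a unit eigenvector of one of these parts, of energy $E$, and apply the mode $\hat\phi_l$ from Lemma 3.5(ii). The eigenvalue is at most the norm of that part at energy $E-l$, plus $ClE|s|^{-15/16}$. At bounded energies we use instead that the modes generate $H_a$ from $\Omega$. By induction, at energy $E$,
$$\|\mathsf X\|\le C(1+E)^2|s|^{-15/16}.$$
By (3.3), therefore, $\|\mathsf D\mathsf X\|\le C(1+E)^4s^{-15/8}$. Lemma 3.3 gives a self-adjoint operator $K$ commuting with $L_0$ such that, at energy $E$,
$$\|K(s)-K\|\le C(1+E)^4s^{-7/8},\qquad\|K\|\le C(1+E)^4. \tag{3.7}$$
By (3.5), $\|K(s)\phi_n\|\le C(1+n)s^{1/16}$. Use this for $s\le(1+n)^{16/5}$, and (3.7) for larger $s$. We obtain $\|K(s)\phi_n\|\le C(1+n)^{6/5}$ for all $s\ge1$.

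**Step 3: the limit is local.** By (3.4) and (3.7), the matrix elements of $2s^{1/16}J(y)/(\varkappa t^0)$ converge, with polynomial bounds, to those of the form $\mathsf j(y)$ defined by
$$[L_0,\mathsf j(y)]=[K,\hat\phi(y)].$$
This equation determines $\mathsf j$, because the energy differences that occur are never zero.

Since $s^{1/16}s^{-15/16}\to0$, (3.6) shows that $\mathsf j(y)$ commutes with pair operators supported away from $y$. By rotation covariance the base point plays no role. By Lemma 3.5(i) we may expand in the distance between the two points of the pair. So $\mathsf j(0)$ commutes with the stress tensor away from $0$. A distribution supported at one point has polynomial Fourier coefficients. Therefore, for finite-energy $w$ and $w'$,
$$n\mapsto\langle w,[L_n,\mathsf j(0)]w'\rangle\quad\text{is a polynomial.} \tag{3.8}$$

**Step 4: identification.** Consider the formal vector $v=\mathsf j(0)\Omega$. By Step 2, its component at level $n$ has norm $O(n^{1/5})$. Also $\|L_{-n}w\|=O(n^{3/2})$. Take $w'=\Omega$ and $n\ge-1$ in (3.8). The polynomial $\langle w,L_nv\rangle$ is $O(n^{17/10})$, so its degree is at most one. Thus
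$$(L_{n+2}-2L_{n+1}+L_n)v=0,\qquad n\ge-1.$$
These operators correspond to the vector fields $(z-1)^2z^{n+1}\partial_z$. Hence $e^{-L_{-1}}v$ is annihilated by all $L_n$ with $n\ge1$. Since $H_\sigma$ is irreducible, $e^{-L_{-1}}v$ is a multiple of the lowest vector. So $v=\beta\hat\phi(0)\Omega$ for some $\beta$.

The difference $\mathsf j'=\mathsf j(0)-\beta\hat\phi(0)$ also satisfies (3.8). If $\mathsf j'w'=0$, then the polynomial in (3.8) vanishes for large $n$, and so $\mathsf j'L_nw'=0$ for every $n$. Starting from $\Omega$, we get $\mathsf j'=0$ on $H_{\mathbf1}$.

This means that $K-\beta L_0$ commutes with $\hat\phi_{\sigma\mathbf1}$. In particular $K\phi_n=\beta(n+\frac1{16})\phi_n$, so $\beta$ is real. Taking adjoints, $K-\beta L_0$ commutes with the pair operators on $H_{\mathbf1}$, and hence with all $L_n$. It annihilates $\Omega$, so it vanishes on $H_{\mathbf1}$, and then also on $H_\sigma$.

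**Step 5: the bound on $\beta$.** Let $p$ be a smooth positive density with mean $\bar p$. The operator with density $sp$ is conjugate to $T^0(s\bar p)$ by a diffeomorphism, which maps $\Omega$ to a smooth vector. The energy of that vector is given by the Schwarzian transformation law of the stress tensor. Using (3.7), we obtain
$$\log Z[sp]=As\bar p+\frac{B_0-\beta/48}{s\bar p}-\frac\beta{96\pi s}\int_0^{2\pi}\Big(\frac{p'^2}{p^3}-\frac1p\Big)dx+o(1/s).$$
Insert this into the inequality $Z[s(1+\eta)]^2\le Z[s(1+\eta+\eta^{\rm r})]\,Z[s]$, with $\eta\ge0$ nonzero and supported in $(0,\pi)$. The first and third terms are integrals of local expressions, so they cancel. Since $1/\bar p$ is strictly convex, what remains is $B_0-\beta/48\ge0$. ∎

## Appendix

We derive the relations (1.4) and (1.5). Put $\zeta=-q=\omega^{-5}$, so that $\zeta^3=\omega$.

### A.1. Two morphisms and a trace identity

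Consider a map $V(x_1)V(x_2)\to V(x_3)$ with components $(g_{00},g_{10},g_{01},g_{11}\cap)$ on $\mathbf{11},\sigma\mathbf1,\mathbf1\sigma,\sigma\sigma$. Write $\mu=(\alpha_i,\beta_i\cap)$ on $V(x_i)$. The map commutes with $\mu$ exactly when
$$\alpha_1g_{10}+\alpha_2g_{01}=\alpha_3g_{00},\qquad\beta_1g_{00}+\omega^{-1}\alpha_2g_{11}=\beta_3g_{10},\qquad\alpha_1g_{11}+\beta_2g_{00}=\beta_3g_{01},$$
$$\beta_1g_{01}+q^{-1}\beta_2g_{10}=0,\qquad q\beta_2g_{10}=\alpha_3g_{11}.$$
The conditions for $\bar\mu$ are the same, with $q$ and $\omega$ inverted. For the target $\mathbf1$, set $\alpha_3=\beta_3=g_{10}=g_{01}=0$. Substituting, and using $\omega=-q^3$, one finds the morphisms of defects
$$\mathsf g=(1-q,\,-q,\,1,\,-q^2x^{-1}\cap):V(x/\zeta)V(x\zeta)\to V(x),$$
$$e=(-x,\,0,\,0,\,\cap):V(x)V(\omega x)\to\mathbf1.$$
Write $V_j=V(x\zeta^j)$. Comparing the four nonzero components shows that on $V_{-2}V_0V_2$
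$$e(\mathsf g\otimes1)=\zeta\,e(1\otimes\mathsf g). \tag{A.1}$$

Let a defect have multiplicities $(n_{\mathbf1},n_\sigma,n_\chi)$. The components of $\mu$ and $f$ are linear maps between multiplicity spaces, along the edges of the path $\mathbf1-\sigma-\chi$. Consider the four *mixed traces*
$$\pi_1=\operatorname{tr}\mu_{\mathbf1\sigma}f_{\sigma\mathbf1},\quad\pi_2=\operatorname{tr}f_{\mathbf1\sigma}\mu_{\sigma\mathbf1},\quad\pi_3=\operatorname{tr}\mu_{\sigma\chi}f_{\chi\sigma},\quad\pi_4=\operatorname{tr}f_{\sigma\chi}\mu_{\chi\sigma}.$$

**Lemma A.1.** *The mixed traces depend only on the multiplicities. A defect with $n_{\mathbf1}=0$ is zero.*

*Proof.* Take traces in (2.2). On the summand $\mathbf1$ we get $\pi_1=\pi_2$. On the summand $\sigma$, with the $\chi$-vertices suitably normalized,
$$\pi_2-\pi_1\cup\cap+\pi_3(P_{\mathbf1}-P_\chi)-\pi_4P_\chi=Qn_\sigma(1-\cup\cap),$$
where $P_a$ are the projections in $\sigma\sigma$. So $\pi_3$ and $\pi_4$ are fixed multiples of $\pi_1-Qn_\sigma$.

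On the summand $\chi$, the right side of (2.2) is nonzero, because the monodromy of $\sigma$ and $\chi$ is $-1$. The resulting equation is $c'(\pi_1-Qn_\sigma)=n_\chi$, for a universal constant $c'$.

To find $c'$, take $V(x_1)V(x_2)$, with multiplicities $(2,2,1)$. The summand $\mathbf{11}$ contributes $2Q$ to $\pi_2$. The singlet in $\sigma\sigma$ contributes two opposite curls, giving $Q(\omega+\omega^{-1})/\sqrt2$. Hence, for every defect,
$$\pi_1=Q\big(n_\sigma+\sqrt2\cos\tfrac\pi8\;n_\chi\big).$$
If $n_{\mathbf1}=0$, then $\pi_1=0$, and so $n_\sigma=n_\chi=0$. ∎

### A.2. Proof of (1.4)

Let $X_j$ be the kernel of $\mathsf g:V_{j-1}V_{j+1}\to V_j$. It has multiplicities $(1,1,1)$. The kernel of $e:V_{-2}V_1\to\mathbf1$ has multiplicities $(1,2,1)$, so it is simple by Lemma A.1.

By (A.1), the map $1\otimes\mathsf g$ sends $X_{-1}V_2$ into this kernel. It is nonzero on the summand $\chi\mathbf1$, and hence it is onto. Its kernel $X'$ has multiplicities $(1,1,1)$, and in the Grothendieck ring
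$$X'=V_{-2}V_0V_2-V_{-1}V_2-V_{-2}V_1+1,\qquad X_8=V_7V_9-V_8.$$
Since $V_j$ corresponds to the shift $[-5j]$, Lemma 2.3 shows that (1.4) is the identity $T_{X'}=T_{X_8}$.

For multiplicities $(1,1,1)$, each term of $T_M$ is a closed walk on the path $\mathbf1-\sigma-\chi$. Its coefficient is a product of scalars, one for each excursion from $\sigma$. There are eight such scalars. Four are fixed multiples of the mixed traces, and these agree for $X'$ and $X_8$ by Lemma A.1. Two involve only $\mu$, and two involve only $\bar\mu$.

The two that involve only $\mu$ are determined by the traces of $C_M=\mu(1\otimes\mu)(\cup\otimes1)$ on the multiplicity spaces. For each of the three characters $d$ of the fusion ring, put $\partial_dM=\sum_ad(a)\operatorname{tr}_aC_M$. This is additive in exact sequences. It also satisfies
$$\partial_d(MM')=\partial_dM\cdot d(M')+d(M)\cdot\partial_dM',$$
because the cross terms change the summands of both factors and so have zero trace.

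We have $\partial_dV(x)=x(\sqrt2+d(\sigma))$. With $\mathsf d=1+d(\sigma)$, it follows that
$$\partial_dX'-\partial_dX_8=x\,(\sqrt2+d(\sigma))\,\big((1-\sqrt2)\,\mathsf d^2+\sqrt2\,\mathsf d-1\big).$$
This vanishes for each of $d(\sigma)=\sqrt2,\,0,\,-\sqrt2$. The computation for $\bar\mu$ is the same, with $x$ inverted. So all eight scalars agree, and $T_{X'}=T_{X_8}$. ∎

### A.3. Proof of Proposition 2.4

Write $T_k,S_k,U_k,D^n_k$ for $t[k],t_2[k],t_4[k],D^{(n)}[k]$, and put $B_k=D^2_k$. Indices are taken modulo $16$. The definitions and (1.4) give
$$T_3T_{-3}=S_0+T_8,\qquad S_0T_{\pm7}=S_{\mp3}+B_{\pm5/2},\qquad S_0T_4=T_{-3}+U_{3/2},$$
together with all shifts of these identities. From them,
$$S_3S_{-3}=S_3(T_0T_{-6}-T_5)=T_0(S_0+B_{11/2})-S_3T_5=T_0S_0+S_8.$$
Using this in turn,
$$S_{-3}\,(S_0T_4-T_{-3}-S_3T_{-1}+T_6)=S_5-S_8T_{15}+B_{21/2}=0.$$
Since $t_2\not\equiv0$, we obtain $S_0T_{-4}=T_3+U_{-3/2}$. So all our identities are invariant under $k\mapsto-k$. This also proves that the $t_a$ are real on the real axis when $t$ is.

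Each identity in the following list is obtained by applying the earlier ones to its middle expression:
$$\begin{aligned}
S_2S_{-2}&=S_2(T_1T_{-5}-T_6)=D^3_0+T_8,\\
S_0S_1-1&=S_0(T_4T_{-2}-T_9)-1=T_{-2}U_{3/2}-S_3=T_3U_{-1/2}-S_{-2},\\
D^4_{1/2}&=T_2(S_2S_{-2}-T_8)-B_{-1/2}=S_2U_{-1/2}-T_{-3},\\
T_5U_{-1/2}&=T_5(S_{-2}T_2-T_{-5})=B_{-5/2}+D^3_1,\\
D^5_0&=T_{-2}D^4_{1/2}-D^3_1=U_{1/2}U_{-1/2}-1,\\
S_{-1}S_0S_1-S_{-1}-S_1&=S_{-1}(T_3U_{-1/2}-S_{-2})-S_1=U_{1/2}U_{-1/2}-1,\\
D^6_{1/2}&=T_3D^5_0-D^4_{-1/2}=U_{1/2}(S_0S_1-1).
\end{aligned}$$
The fifth line is (1.5) for $a=4$. The sixth says that the third tridiagonal determinant built from $S$ equals $t_8$. The last says that $D^{(6)}=t_4t_6$.

Tridiagonal determinants satisfy $D^n_{1/2}D^n_{-1/2}=1+D^{n-1}_0D^{n+1}_0$. Applied to $T$ with $n\le5$, this gives (1.5) for $a=1,3,5,7,8$. Applied to $S$ with $n\le2$, it gives (1.5) for $a=2,6$. ∎

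## References

[ARW] F. Ambrosino, I. Runkel, G. Watts, *Non-local charges from perturbed defects via SymTFT in 2d CFT*, arXiv:2504.05277.

[AZ] Al. Zamolodchikov, *Thermodynamic Bethe ansatz in relativistic models*, Nucl. Phys. B 342 (1990).

[BI] B. Bayraktaroglu, K. Izyurov, *Critical Ising correlations on a torus*, arXiv:2506.11324.

[BLZ] V. Bazhanov, S. Lukyanov, A. Zamolodchikov, *Integrable quantum field theories in finite volume: excited state energies*, Nucl. Phys. B 489 (1997).

[BNW] V. Bazhanov, B. Nienhuis, S. O. Warnaar, *Lattice Ising model in a field: $E_8$ scattering theory*, Phys. Lett. B 322 (1994).

[BR] D. Buecher, I. Runkel, *Integrable perturbations of conformal field theories and Yetter–Drinfeld modules*, J. Math. Phys. 55 (2014).

[CGN] F. Camia, C. Garban, C. Newman, *Planar Ising magnetization field II*, arXiv:1307.3926.

[CHI] D. Chelkak, C. Hongler, K. Izyurov, *Conformal invariance of spin correlations in the planar Ising model*, Ann. of Math. 181 (2015).

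[CJN1] F. Camia, J. Jiang, C. Newman, *Exponential decay for the near-critical scaling limit of the planar Ising model*, Comm. Pure Appl. Math. 73 (2020).

[CJN2] F. Camia, J. Jiang, C. Newman, *The Gaussian process for particle masses in the near-critical Ising model*, arXiv:2111.05134.

[Co] R. Coldea et al., *Quantum criticality in an Ising chain: experimental evidence for emergent $E_8$ symmetry*, Science 327 (2010).

[DSZ] P. Di Francesco, H. Saleur, J.-B. Zuber, *Critical Ising correlation functions in the plane and on the torus*, Nucl. Phys. B 290 (1987).

[F] V. Fateev, *The exact relations between the coupling constants and the masses of particles for the integrable perturbed conformal field theories*, Phys. Lett. B 324 (1994).

[FK] D. Friedan, A. Konechny, *Boundary entropy of one-dimensional quantum systems at low temperature*, Phys. Rev. Lett. 93 (2004).

[GW] R. Goodman, N. Wallach, *Projective unitary positive-energy representations of $\mathrm{Diff}(S^1)$*, J. Funct. Anal. 63 (1985).

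[H] Y.-Z. Huang, *Virasoro vertex operator algebras, the (nonmeromorphic) operator product expansion and the tensor product theory*, J. Algebra 182 (1996).

[HK] Y.-Z. Huang, L. Kong, *Modular invariance for conformal full field algebras*, Trans. Amer. Math. Soc. 362 (2010).

[K] B. Kaufman, *Crystal statistics II*, Phys. Rev. 76 (1949).

[KM] T. Klassen, E. Melzer, *Purely elastic scattering theories and their ultraviolet limits*, Nucl. Phys. B 338 (1990).

[L] T. Lyons, *Differential equations driven by rough signals I*, Math. Res. Lett. 1 (1994).

[N] C. Newman, *Gaussian correlation inequalities for ferromagnets*, Z. Wahrsch. Verw. Gebiete 33 (1975).

[Na] T. Nakanishi, *Dilogarithm identities for conformal field theories and cluster algebras: simply laced case*, Nagoya Math. J. 202 (2011).

[PL] O. Penrose, J. Lebowitz, *On the exponential decay of correlation functions*, Comm. Math. Phys. 39 (1974).

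[R] I. Runkel, *Non-local conserved charges from defects in perturbed conformal field theory*, arXiv:1004.1909.

[RS] K.-H. Rehren, B. Schroer, *Einstein causality and Artin braids*, Nucl. Phys. B 312 (1989).

[S] J. Suzuki, *Quantum Jacobi–Trudi formula and $E_8$ structure in the Ising model in a field*, Nucl. Phys. B 528 (1998).

[W] A. Wassermann, *Operator algebras and conformal field theory III*, Invent. Math. 133 (1998).

[WNS] S. O. Warnaar, B. Nienhuis, K. Seaton, *New construction of solvable lattice models including an Ising model in a field*, Phys. Rev. Lett. 69 (1992).

[YZ] V. Yurov, Al. Zamolodchikov, *Truncated-fermionic-space approach to the critical 2D Ising model with magnetic field*, Int. J. Mod. Phys. A 6 (1991).

[Z] A. Zamolodchikov, *Integrals of motion and S-matrix of the (scaled) $T=T_c$ Ising model with magnetic field*, Int. J. Mod. Phys. A 4 (1989).

[ZPG] Y.-K. Zhou, P. Pearce, U. Grimm, *Fusion of dilute $A_L$ lattice models*, Physica A 222 (1995).
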